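\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.05in]{geometry}
\newcommand\CC{\mathbb C}\newcommand\QQ{\mathbb Q}\newcommand\RR{\mathbb R}\newcommand\ZZ{\mathbb Z}
\newcommand\bA{\mathbb A}\newcommand\bW{\mathbb W}\newcommand\bD{\mathbb D}\newcommand\bL{\mathbb L}
\newcommand\cS{\mathcal S}\newcommand\cO{\mathcal O}\newcommand\cG{\mathcal G}\newcommand\cE{\mathcal E}
\newcommand\cX{\mathcal X}\newcommand\cL{\mathcal L}\newcommand\cR{\mathcal R}
\newcommand\fP{\mathfrak P}\newcommand\fg{\mathfrak g}\newcommand\fk{\mathfrak k}\newcommand\fp{\mathfrak p}
\newcommand\bK{\mathbf K}\newcommand\half{\tfrac12}
\DeclareMathOperator\GL{GL}\DeclareMathOperator\PGL{PGL}\DeclareMathOperator\Un{U}
\DeclareMathOperator\Tr{Tr}\DeclareMathOperator\tr{tr}\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Meas{Meas}\DeclareMathOperator\Ad{Ad}
\newtheorem{theorem}{Theorem}[section]
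\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}

\title{Square roots of $p$-adic $L$-functions over arbitrary number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $p$-adic $L$-function of Bertolini--Darmon--Prasanna interpolates torus periods, that is, square roots of central $L$-values, against characters of large infinity type. It is built from CM points on a Shimura curve. We construct it for weight two forms over an arbitrary number field, where there is no Shimura variety. More generally, we interpolate square roots of central standard $L$-values of unitary groups of any rank over any number field, assuming multiplicity one in rank at least three. The measure comes from the equivariant cohomology of an indefinite line bundle on a CM abelian variety.
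\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E/F$ be a quadratic extension of number fields, $\Pi$ a cuspidal representation of $\PGL_2(\bA_F)$, and $\chi$ a character of $E^\times\bA_F^\times\backslash\bA_E^\times$. Waldspurger \cite{W85} showed that $L(\half,\Pi_E\otimes\chi)$ is, up to local factors, the square of the norm of a torus period. One therefore expects the $p$-adic $L$-function of this family to be a square. For $F=\QQ$ and $\chi$ of large infinity type, its square root is the function of Bertolini--Darmon--Prasanna \cite{BDP13}, obtained by evaluating Shimura--Maass derivatives at CM points. Chan \cite{Ch18} used theta lifts to identify torus periods of CM forms on two quaternion algebras, with a view to taking their $p$-adic limits. Her identity holds over every number field. The $p$-adic theory of these periods has required $F$ to be totally real, since otherwise there are no CM points and no Shimura--Maass operators.

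In this paper we remove that restriction. Let $K$ be a CM field, let $F$ be \emph{any} number field that contains the maximal totally real subfield of $K$ but not $K$, and put $E=FK$. Let $\Sigma$ be a $p$-ordinary CM type of $E$ lifted from $K$; we allow $p=2$ and ramified $p$. Let $\pi$ be a cuspidal representation of a unitary group in $n$ variables over $E/F$, and let $\mu$ be a Hecke character of $E$ with
\begin{equation}\label{e:mu}
\mu|_{\bA_F^\times}=\epsilon_{E/F}^n,\qquad \mu_\infty(z)=\prod_{\sigma\in\Sigma}\bigl(\sigma(z)/|\sigma(z)|\bigr)^{-n}.
\end{equation}
We twist $\mu$ by anticyclotomic characters $\tilde\nu$ of $p$-power conductor and weight $k\in\ZZ_{\ge0}^\Sigma$. Their $p$-adic avatars $\hat\nu$ are characters of a profinite group $\cG$. Section \ref{s:def} explains this notation, the CM period $\Omega$, and hypotheses (H1)--(H3). These ask that $\pi$ be generic at split places, of lowest cohomological weight and holomorphic type at infinity, and of multiplicity one.

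\begin{main}
Assume that $\pi$ satisfies \textup{(H1)--(H3)}. There are a bounded $\CC_p$-valued measure $\vartheta$ on $\cG$ and an element $t_0\in\cG$ such that, for every admissible $\nu$ of weight $k$ and $\chi=\mu\tilde\nu$,
\begin{equation}\label{e:main}
\Bigl(\int_\cG\hat\nu\,d\vartheta\Bigr)^2=\hat\nu(t_0)\cdot\Omega^{2nk}(-2\pi i)^{n|k|}\prod_{\sigma\in\Sigma}\prod_{j=0}^{n-1}(k_\sigma+j)!\cdot\cE_p(\chi)\cdot L(\half,\pi\times\chi),
\end{equation}
where $\cE_p(\chi)=\prod_{w\mid\fP}\epsilon(\half,\pi_w\otimes\chi_w,\psi_w)\,L(\half,\pi_w\otimes\chi_w)^{-2}$.
\end{main}

For $n\le2$ we verify the hypotheses. We thus obtain the Bertolini--Darmon--Prasanna $p$-adic $L$-function of \emph{every} weight two cuspidal representation of $\PGL_2$ over \emph{every} number field (Corollary \ref{c:GL2}). The simplest new example is $F=\QQ(i)$, $K=\QQ(\sqrt{-7})$, with $\Pi$ a Bianchi form and $p$ split in $K$. If $\chi_{\rm can}$ is the canonical character of $K$, then $\vartheta$ interpolates square roots of
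\[
L\bigl(\half,\Pi_E\otimes(\chi_{\rm can}^{2k+2}\circ N_{E/K})\bigr),\qquad k\ge0.
\]
The theorem has content when the root number is $+1$. We do not prove that $\vartheta\neq0$ in that case, and we do not determine an algebraic or optimal integral normalization of $\vartheta$.

The contribution of this paper is the case where $F$ has a complex place. For totally real $F$, the case $n=2$ is treated in \cite{BDP13,Br11,Hs14,LZZ18}, and $p$-adic standard $L$-functions of unitary groups are constructed in \cite{EHLS20}. Square roots for $n=1$ and $F=\QQ$ go back to Sofer \cite{So96}; see also \cite{Ya97,Fi06}. Over general $F$, torus periods against finite order characters can be interpolated topologically \cite{BG18}. That is the other critical range, and it involves no CM period. In the range considered here, Kings--Sprang \cite{KS25,KS26} construct $p$-adic $L$-functions for Hecke characters of $E$. They interpolate the $L$-values, not their square roots.

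We use the theta correspondence between two unitary groups of the same rank. For $n=2$ these come from two quaternion algebras, as in Harris \cite{Ha93}. The CM type makes the underlying symplectic space into the Lie algebra of an abelian variety $X$, which carries an \emph{indefinite} line bundle $L$. Arithmetic subgroups of both unitary groups act on $(X,L)$. The theta kernel is an equivariant coherent cohomology class of $L$, and differentiation along $X$ replaces the Shimura--Maass operator. Restricting equivariant coherent classes to the formal group of a CM abelian variety is the idea of Kings--Sprang. Equivariant cohomology of indefinite line bundles is used by Kallal--Venkatesh to give an algebraic version of Kudla--Millson theory; see \cite{Ka26}. The two further points here are that the class pairs nontrivially with cusp forms at complex places (Proposition \ref{p:complex}), and that the resulting period has an exact square (Proposition \ref{p:square}).

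\subsection{Outline}
Sections \ref{s:def} and \ref{s:weil} contain notation and the properties of the Weil representation that we need. In Section \ref{s:special} we construct an archimedean cocycle and show that its zeta integrals are nonzero. In Section \ref{s:rallis} we compute the square of a global period. In Section \ref{s:measure} we interpolate this period and prove the Main Theorem. Section \ref{s:examples} treats $n\le2$.

\section{Definitions}\label{s:def}

\subsection{Fields and characters}
Fix an isomorphism $\CC\cong\CC_p$ and use it without mention. Write $x\mapsto\bar x$ for the involution of $E/F$, and $E^1$ for the norm one torus. Let $\Sigma_K$ be a CM type of $K$ that is \emph{$p$-ordinary}: the $p$-adic places induced by $\Sigma_K$ are disjoint from their conjugates. Then $p\cO_K=\fP\bar\fP$ with $\fP$ supported on those places, and every $p$-adic place of $F$ splits in $E$.

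Let $\Sigma$ be the set of embeddings $E\to\CC$ above $\Sigma_K$. For $\sigma\in\Sigma$ define $\sigma'\in\Sigma$ by $\sigma'(x)=\overline{\sigma(\bar x)}$. Fixed points of $\sigma\mapsto\sigma'$ correspond to real places of $F$, and the other orbits to complex places. For $k\in\ZZ_{\ge0}^\Sigma$ put $|k|=\sum k_\sigma$ and $x^k=\prod\sigma(x)^{k_\sigma}$. The latter makes sense for $x\in E\otimes\RR$. It also makes sense for $x\in E\otimes\QQ_p$, and then depends only on the component in $E_\fP=\prod_{w\mid\fP}E_w$.

Let $U^p$ be the maximal compact subgroup of $E^1(\bA_{F,f}^p)$ and set
\[
\cG=E^1(\bA_{F,f})/\overline{E^1(F)U^p}.
\]
A character $\nu$ of $E^1(F)\backslash E^1(\bA_F)/U^p$ is \emph{admissible of weight $k$} if $\nu_\infty(t)=t^{-k}$. It is unitary, so $k_\sigma=k_{\sigma'}$. It is trivial at each finite nonsplit place. We put
\[
\tilde\nu(x)=\nu(x/\bar x)\quad(x\in\bA_E^\times),\qquad \hat\nu(t)=\nu(t)\,t_p^{-k}\quad(t\in\cG).
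\]
Let $\psi$ be the character of $\QQ\backslash\bA_\QQ$ with $\psi_\infty(x)=e^{2\pi ix}$, and let $\psi_w=\psi\circ\Tr$ on $E_w$.

\subsection{Periods}\label{s:periods}
The torus $A=\CC^\Sigma/\cO_E$ is isogenous to a power of an abelian variety of CM type $\Sigma_K$, so it has good reduction over $R=\cO_{\CC_p}$. The action of $\cO_K$ on the Lie algebra shows that $A[\bar\fP^\infty]$ is \'etale and that $A[\fP^\infty]$ has dimension equal to its height. Hence the formal group $\hat A$ is a formal torus with $p$-divisible group $A[\fP^\infty]$.

For $y$ in the inverse different of $E_\fP$, let $\xi_y$ be the character of $\hat A$ given on torsion points by $u\mapsto\psi_p(\Tr(yu))$. The map $y\mapsto d\log\xi_y$ is $\cO_E\otimes\ZZ_p$-linear and its image spans the cotangent space. So there are $\Omega_\sigma\in\CC_p^\times$ with
\begin{equation}\label{e:period}
d\log\xi_y=\sum_{\sigma\in\Sigma}\Omega_\sigma^{-1}\sigma(y)\,dz_\sigma .
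\end{equation}
Thus $\Omega_\sigma$ is the ratio of the $p$-adic to the complex CM period. Put $\Omega^k=\prod\Omega_\sigma^{k_\sigma}$.

\subsection{Representations}
Let $V$ be the Hermitian space $\mathrm{diag}(a_1,\dots,a_n)$ over $E$, and let $\pi$ be an irreducible unitary cuspidal representation of $\Un(V)(\bA_F)$. If $v=w\bar w$ is split, which includes the complex places, then $\pi_w$ denotes $\pi_v$ viewed as a representation of $\GL_n(E_w)$. So $\pi_{\bar w}\cong\pi_w^\vee$. Our hypotheses are the following.
\begin{enumerate}
\item[(H1)] $\pi_v$ is generic at every split place.
\item[(H2)] At complex places, $\pi_v$ has nonzero relative Lie algebra cohomology with trivial coefficients. At real places, $\pi_v$ is the holomorphic or antiholomorphic discrete series with the infinitesimal character of the trivial representation (so $\pi_v$ is trivial if $V_v$ is definite).
\item[(H3)] For every Hermitian space $V'$ of dimension $n$, any cuspidal representation of $\Un(V')$ that agrees with $\pi$ at all finite split places has multiplicity one in the space of cusp forms.
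\end{enumerate}
We write $L(s,\pi\times\chi)$ for the standard $L$-function of the doubling method \cite{Y14}, without archimedean factors. Its factor at a split place is $L(s,\pi_w\otimes\chi_w)L(s,\pi_{\bar w}\otimes\chi_{\bar w})$. A unitary generic representation has exponents of absolute value less than $\half$, so this factor is finite at $s=\half$.

\section{Weil representations}\label{s:weil}

Let $W=\mathrm{diag}(\delta_1,\dots,\delta_n)$ be a skew-Hermitian space. It will be chosen in Section \ref{s:rallis}. On $\bW=V\otimes_EW=M_n(E)$ we have the forms
\[
(x,y)=\sum_{i,j}a_i\delta_jx_{ij}\bar y_{ij},\qquad\langle x,y\rangle=\Tr_{E/\QQ}(x,y).
\]
An element $g=(g_1,g_2)$ of $G=\Un(V)\times\Un(W)$ acts by $gx=g_1x\,{}^tg_2$. We put
\[
\det g=\det g_1\det g_2,\qquad\Delta=\prod_i(-2a_i\delta_i)\in E^\times .
\]

\subsection{Normalizations}
Let $(\rho,\cS=\cS_\infty\otimes\cS_f)$ be the smooth Heisenberg representation of $\bW_\bA$, with
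\[
\rho(x)\rho(y)=\psi(\langle x,y\rangle)\rho(x+y),
\]
and let $\Theta\colon\cS\to\CC$ be the theta distribution. Kudla's splitting \cite{K94}, with the character $\mu$ for both groups, gives a representation $\omega$ of $G(\bA_F)$ on $\cS$ such that $\omega(g)\rho(x)\omega(g)^{-1}=\rho(gx)$. The functional $\Theta$ is invariant under $\rho(\bW)$ and $\omega(G(F))$. Replacing $\mu$ by $\mu\tilde\nu$ multiplies $\omega$ by $\nu\circ\det$.

Our conventions are fixed by the following two standard descriptions. At a split place $v=w\bar w$ we may take $\cS_v=\cS(\bW_w)$, for either choice of $w$. Then, for $y\in\bW_w$ and $u\in\bW_{\bar w}$,
\begin{equation}\label{e:split}
\begin{gathered}
\rho(y)\phi(x)=\phi(x+y),\qquad\rho(u)\phi(x)=\psi(-2\langle u,x\rangle)\phi(x),\\
\omega(g)\phi(x)=\mu_w(\det g_w)\,|\det g_w|_w^{-n/2}\,\phi(g^{-1}x).
\end{gathered}
\end{equation}
The two choices are related by the Fourier transform with kernel $\psi(-2\langle\cdot,\cdot\rangle)$. At infinity, the differential of $\omega$ is that of the metaplectic representation plus that of the character $g\mapsto\mu_\infty(a)$, where $\det g=a/\bar a$ with $a$ near $1$.

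\subsection{The infinite places}
Give $\bW_\RR=M_n(\CC)^\Sigma$ the complex structure defined by $\Sigma$. Then $\langle\,,\rangle$ is the imaginary part of the Hermitian form
\[
H(x,y)=2i\sum_{\sigma}\sum_{i,j}\sigma(a_i\delta_j)\,x_{\sigma,ij}\,\overline{y_{\sigma',ij}},
\]
and $G_\infty$ acts $\CC$-linearly, preserving $H$. Each complex place contributes signature $(n^2,n^2)$ to $H$.

Write $d\rho(y)=\nabla_y+\bar\nabla_y$, with the two terms linear and antilinear in $y$. The $\nabla_y$ commute with each other, and
\begin{equation}\label{e:ccr}
\nabla_y^*=-\bar\nabla_y,\qquad[\nabla_u^*,\nabla_y]=2\pi H(y,u).
\end{equation}
Given a basis $(e_\alpha)$ of $\bW_\RR$, let $\partial_\alpha$ be the linear combinations of the $\bar\nabla$'s with $[\partial_\alpha,\nabla_{e_\beta}]=\delta_{\alpha\beta}$. For $A\in\fg=\mathrm{Lie}\,G_\infty$ the metaplectic action is the symmetrized operator $\sum\nabla_{Ae_\alpha}\partial_\alpha+\half\tr_\CC A$. By \eqref{e:mu}, the character $\mu_\infty$ contributes $-\half\tr_\CC A$. Hence
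\begin{equation}\label{e:normal}
\omega(A)=\sum_\alpha\nabla_{Ae_\alpha}\partial_\alpha .
\end{equation}
Using the standard basis $e_{\sigma,ij}$, define
\[
D^k=\prod_{\sigma\in\Sigma}\det(\nabla_{\sigma,ij})^{k_\sigma},\qquad B(k)=(-2\pi i)^{n|k|}\Delta^k\prod_{\sigma\in\Sigma}\prod_{j=0}^{n-1}\frac{(k_\sigma+j)!}{j!}.
\]
Let $\mathfrak z_V,\mathfrak z_W$ be the centers of the complex enveloping algebras of the two factors of $G_\infty$.

\begin{lemma}\label{l:capelli}
Let $\nu$ be admissible of weight $k$.
\begin{enumerate}
\item[(a)] $D^k$ intertwines $\omega_\infty$ with $\omega_\infty\otimes(\nu_\infty\circ\det)$.
\item[(b)] $(D^k)^*D^k=\omega(z)$ for some $z\in\mathfrak z_V$ that acts on the trivial representation by $B(k)$.
\item[(c)] For each $z'\in\mathfrak z_W$ there is $z\in\mathfrak z_V$ such that $\omega(z')=\omega(z)$ and $z,z'$ act on the trivial representation by the same scalar.
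\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from $\omega(g)\nabla_y\omega(g)^{-1}=\nabla_{gy}$.

We have $\fg_\CC=\bigoplus_\sigma(\mathfrak{gl}_n\oplus\mathfrak{gl}_n)$. In the Weyl algebra generated by the $\nabla_{\sigma,ij}$ and $\partial_{\sigma,ij}$, formula \eqref{e:normal} is the usual action on polynomials in the matrices $(\nabla_{\sigma,ij})$. The $\fg$-invariant operators are the image of $\mathfrak z_V$, and also of $\mathfrak z_W$ \cite{HU91}. The polynomial $1$ spans a trivial representation. This proves (c).

By \eqref{e:ccr}, $\nabla_{\sigma',ij}^*=4\pi i\,\sigma(a_i\delta_j)\partial_{\sigma,ij}$. Since $k_\sigma=k_{\sigma'}$,
\[
(D^k)^*D^k=(-2\pi i)^{n|k|}\Delta^k\prod_\sigma\det(\partial_{\sigma,ij})^{k_\sigma}\det(\nabla_{\sigma,ij})^{k_\sigma}.
\]
This operator is invariant. It sends $1$ to $B(k)$, by Cayley's identity $\det(\partial)\det(x)^s=s(s+1)\cdots(s+n-1)\det(x)^{s-1}$.
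\end{proof}

\subsection{Conjugation}
Realize $\cS$ on $M_n(\bA_F)$, using the polarization $\bW=M_n(F)\oplus\delta_1M_n(F)$. Let $J=\bigotimes J_v$ be complex conjugation of functions. Then $J\rho(x)J=\rho(\bar x)$ and $\Theta(J\phi)=\overline{\Theta(\phi)}$.

\begin{lemma}\label{l:J}
We have $J\omega(g)J=\omega(\bar g)$, and $JD^k=D^kJ$ for every admissible weight $k$. At a split place, up to a scalar, $J_v$ is the map $\cS(\bW_w)\to\cS(\bW_{\bar w})$ sending $\phi$ to $x\mapsto\overline{\phi(\bar x)}$.
\end{lemma}

\begin{proof}
The last assertion follows from \eqref{e:split} and the irreducibility of $\rho_v$. Irreducibility also gives $J\omega(g)J=\varepsilon(g)\omega(\bar g)$ for a character $\varepsilon$, and applying $\Theta$ shows that $\varepsilon$ is automorphic. By \eqref{e:split} and $\mu_{\bar w}=\mu_w^{-1}$, it is trivial at every split place. Strong approximation shows that $\varepsilon$ factors through the two determinants. A Hecke character of $E$ that is trivial at all split places is trivial, so $\varepsilon=1$. Finally $J\nabla_{\sigma,ij}J=\nabla_{\sigma',ij}$ and $k_\sigma=k_{\sigma'}$.
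\end{proof}

\section{Special vectors in the Weil representation}\label{s:special}

\subsection{A cocycle}
Let $\bK\subset G_\infty$ be a maximal compact subgroup. It is connected. Write $\fg=\fk\oplus\fp$ and $\bD=G_\infty/\bK$. Choose, place by place, a $\bK$-stable orthogonal decomposition $\bW_\RR=\bW^+\oplus\bW^-$ into positive and negative spaces for $H$. Explicit choices are made below. Take a basis $(e_\alpha)$ adapted to it, with $e_1,\dots,e_q$ spanning $\bW^-$. Let $\phi_0\in\cS_\infty$ be the Gaussian, which is killed by $\bar\nabla_y$ for $y\in\bW^+$ and by $\nabla_y$ for $y\in\bW^-$. Define
\begin{equation}\label{e:cocycle}
\varphi\in\Hom_\bK(\wedge^q\fp,\cS_\infty),\qquad\varphi(A_1,\dots,A_q)=\det\bigl(\nabla_{A_ie_\alpha}\bigr)_{1\le i,\alpha\le q}\,\phi_0 .
\end{equation}
It is the wedge product of its local analogues $\varphi_v$.

Consider the complex $C^\bullet=\cS_\infty\otimes\wedge^\bullet_\CC\bW_\RR$ with differential $\mathsf d=\sum\partial_\alpha\otimes(e_\alpha\wedge\cdot)$. If we identify $y\in\bW_\RR$ with the $(0,1)$-form $-2\pi H(y,dz)$, then $\mathsf d=\sum\bar\nabla_{e_\alpha}\otimes d\bar z_\alpha$.

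\begin{lemma}\label{l:cocycle}
There are $\Phi^j\in\Hom_\bK(\wedge^j\fp,C^{q-j})$, for $0\le j\le q$, with $\Phi^q=\pm\varphi$ and
\[
\mathsf d\Phi^0=0,\qquad d\Phi^j=\mathsf d\Phi^{j+1},\qquad d\Phi^q=0 .
\]
Here $d$ is the differential of the $(\fg,\bK)$-complex.
\end{lemma}

\begin{proof}
Let $i_\alpha$ be contraction with the dual basis, and put $\iota_A=\sum\nabla_{Ae_\alpha}\otimes i_\alpha$. The $\iota_A$ anticommute. If $L_A$ is the action of $A$ on $C^\bullet$, then $[L_A,\iota_{A'}]=\iota_{[A,A']}$, and \eqref{e:normal} gives Cartan's formula $\mathsf d\iota_A+\iota_A\mathsf d=L_A$.

The element $c=\phi_0\otimes e_1\wedge\dots\wedge e_q$ is killed by $\mathsf d$ and by $\iota_A$ for $A\in\fk$. Hence it is $\bK$-invariant. Put $\Phi^j(A_1,\dots,A_j)=\iota_{A_1}\cdots\iota_{A_j}c$. These are relative cochains. Moving $\mathsf d$ to the right with Cartan's formula gives $\mathsf d\Phi^{j+1}=d\Phi^j$, and $\Phi^{q+1}=0$.
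\end{proof}

\subsection{Local zeta integrals}
Let $v$ be archimedean or split. For $\phi\in\cS_v$ and $f\in\pi_v$ put
\[
Z_{v,\nu}(\phi,f)=\int_{\Un(V_v)}\langle\omega(g)\phi,\phi\rangle\langle\pi(g)f,f\rangle\,\nu_v(\det g)\,dg .
\]
This converges absolutely, since $\pi_v$ is a discrete series or a unitary generic representation of $\GL_n$. We omit the subscript $\nu$ when there is no twist. Lemma \ref{l:capelli} and (H2) give
\begin{equation}\label{e:Zk}
Z_{\infty,\nu}(D^k\phi,f)=B(k)\,Z_\infty(\phi,f),
\end{equation}
and likewise at each infinite place separately.

Now let $v=w\bar w$ be split. Let $\pi_v'$ be the representation $h\mapsto\pi_{\bar w}^\vee({}^th^{-1})$ of $\Un(W_v)=\GL_n(E_{\bar w})$. It is isomorphic to $\pi_{\bar w}$. For $\phi\in\cS(\bW_{\bar w})$ and $\chi=\mu\tilde\nu$ put
\begin{equation}\label{e:GJ}
\ell_{w,\nu}(\phi,f,f')=\int_{\GL_n(E_{\bar w})}\phi(x)\,\langle\pi_{\bar w}(x^{-1})f,f'\rangle\,\chi_{\bar w}(\det x)^{-1}|\det x|_{\bar w}^{n/2}\,d^\times x .
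\end{equation}
This is the Godement--Jacquet integral \cite{GJ72} of $\pi_w\otimes\chi_w$ at $s=\half$. By (H1) it converges absolutely in a half-plane containing that point. It is a nonzero $G_v$-invariant functional on $\omega_v\otimes(\nu_v\circ\det)\otimes\pi_v\otimes\pi_v'$. A change of variables gives
\begin{equation}\label{e:Zsplit}
Z_{v,\nu}(\phi,f)=c_v\|\ell_{w,\nu}(\phi,f,\cdot)\|^2,
\end{equation}
where $c_v>0$ depends only on the Haar measures.

\subsubsection{Complex places}
Let $v$ be complex, and let $\bar w$ be the place given by $\sigma\in\Sigma$. In the model $\cS(\bW_{\bar w})=\cS(M_n(\CC))$, formula \eqref{e:split} shows that $\nabla_{\sigma,ij}=\partial/\partial x_{ij}$, and that $\nabla_{\sigma',ij}$ is a nonzero multiple of $\overline{x_{ij}}$. We take $\bK_v=\Un(n)\times\Un(n)$ and $\phi_0=e^{-\tr xx^*}$. Thus $\bW_v^-$ corresponds to the span of the operators $\partial/\partial x_{ij}+\overline{x_{ij}}$.

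\begin{proposition}\label{p:complex}
The functional $\ell_w$ does not vanish on $\varphi_v(\wedge^{n^2}\fp_{v,\CC})\otimes\pi_v\otimes\pi_v'$.
\end{proposition}

\begin{proof}
Put $N=n^2$ and index the entries of $x$ by $\alpha$. An element $A\in\fp_v$ acts on $\CC^N$ by a Hermitian matrix. If $\nabla_{e_\alpha}=\partial/\partial x_\alpha+\overline{x_\alpha}$, then
\[
\nabla_{Ae_\alpha}=[\omega(A),\nabla_{e_\alpha}]=\sum_\beta A_{\beta\alpha}\bigl(\partial/\partial x_\beta-\overline{x_\beta}\bigr).
\]
On the product of $\phi_0$ with an antiholomorphic polynomial, this is multiplication by $-2\overline{(Ax)_\alpha}$. Hence
\[
\varphi_v(A_1,\dots,A_N)(x)=(-2)^N\,\overline{\det\nolimits_N(A_1x,\dots,A_Nx)}\;\phi_0(x).
\]
The two summands of $\fp_v$ act by left and right multiplication by Hermitian matrices. For invertible $x$ we have
\[
\det\nolimits_N(S_1x,\dots,S_{N-j}x,xT_1,\dots,xT_j)=(\det x)^n\det\nolimits_N(S_1,\dots,S_{N-j},\Ad(x)T_1,\dots,\Ad(x)T_j).
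\]
Hermitian matrices span $\mathfrak{gl}_n(\CC)$. So the image of $\varphi_v$ contains $\overline{(\det x)^nm(x)}\,\phi_0(x)$ for every $j$ and every matrix coefficient $m$ of $\wedge^j\Ad$.

By \eqref{e:mu}, $\mu_{\bar w}(\det x)^{-1}|\det x|_{\bar w}^{n/2}=(\det x)^n$. The values of $\ell_w$ in question therefore include the value at $s=0$ of
\[
I(s)=\int_{\GL_n(\CC)}M(x)\,e^{-\tr xx^*}\,|\det x|_{\bar w}^{n+s}\,d^\times x
\]
for every $\Un(n)$-finite matrix coefficient $M$ of the admissible representation $\tau=\overline{\wedge^j\Ad}\otimes\pi_{\bar w}^\vee$. Being a sum of integrals of the type \eqref{e:GJ}, $I(s)$ is holomorphic in a half-plane containing $0$.

By (H2), we can choose $j$ so that $\tau^{\Un(n)}\ne0$. This space is finite-dimensional, so it contains an eigenvector for the commutative spherical Hecke algebra. We may therefore take $M$ to be a zonal spherical function. By Harish-Chandra's formula and the Iwasawa decomposition, $I(s)$ is then a nonzero multiple of $\prod_{i=1}^n\Gamma(s+\lambda_i)$ for large $\mathrm{Re}\,s$, with some $\lambda_i\in\CC$. The Gamma function has no zeros, so $I(0)\neq0$.
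\end{proof}

\subsubsection{Real places}
Let $v$ be real, let $\sigma$ lie above it, and let $V_v$ have signature $(a,b)$. We say that $W_v$ \emph{matches} $V_v$ if the Hermitian form $\mathrm{diag}(2i\sigma(\delta_j))$ also has signature $(a,b)$. In that case write $V_v=V^+\oplus V^-$ and $W_v=W^+\oplus W^-$. Let $\bK_v$ be the stabilizer of these decompositions, and put $\bW_v^-=(V^+\otimes W^-)\oplus(V^-\otimes W^+)$.

\begin{proposition}\label{p:real}
If $W_v$ matches $V_v$, then $Z_v(\phi_1,f)>0$ for some $\phi_1\in\varphi_v(\wedge^{2ab}\fp_{v,\CC})$ and $f\in\pi_v$.
\end{proposition}

\begin{proof}
Put $\fp_V^\pm=\Hom(V^\mp,V^\pm)$, and similarly for $W$. After interchanging the labels $\pm$ on both spaces if necessary, $\pi_v$ has an extreme weight vector $f$ of type $\wedge^{ab}\fp_V^-$. Evaluate \eqref{e:cocycle} on $\wedge^{ab}\fp_V^+\otimes\wedge^{ab}\fp_W^+$. The matrix is block diagonal, and the value is
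\[
\phi_1=\pm\det(\nabla_{++})^{2b}\phi_0\neq0,
\]
where $\nabla_{++}$ is the $a\times a$ matrix of operators attached to a basis of $V^+\otimes W^+$. This vector has type $\wedge^{ab}\fp_V^+$. So the integrand of $Z_v(\phi_1,f)$ is bi-invariant under $\Un(a)\times\Un(b)$.

Decompose the Weil representation as a tensor product according to $W^+\oplus W^-$. By \eqref{e:normal}, the $W^+$-factor of $\phi_1$ is killed by $\fp_V^-$ and the $W^-$-factor is killed by $\fp_V^+$. Thus each of these two factors, like $f$, is an extreme weight vector of scalar type. Restrict to the commuting copies of $\mathrm{SU}(1,1)$ that contain a maximal split torus. On that torus each of the three matrix coefficients is a positive multiple of some $\prod_i(\cosh t_i)^{-m_i}$. The integrand is therefore positive.
\end{proof}

At real places, $\varphi_v$ is the restriction of the classical holomorphic cocycle in the Fock model; compare \cite[Chapter VIII]{BW}.

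\section{An explicit Rallis inner product formula}\label{s:rallis}

\subsection{Global theta lifts}
For admissible $\nu$, $\phi\in\cS$ and $f\in\pi$, define an automorphic form on $\Un(W)$ by
\[
\theta_\nu(\phi,f)(g_2)=\int_{[\Un(V)]}\Theta(\omega(g)\phi)\,\nu(\det g)\,f(g_1)\,dg_1,\qquad g=(g_1,g_2).
\]
It is cuspidal. Otherwise, by the tower property, $\pi$ has a nonzero lift to a unitary group in $m\le n-2$ variables. At an unramified split place the Satake parameter of $\pi$ then has an exponent $(n-m-1)/2\ge\half$ \cite{Mi08}, contrary to (H1).

We use the following known results, valid over any number field.
\begin{enumerate}
\item[(T1)] \emph{Howe duality} \cite{Ho89,Mi08,GT16}. Given $\pi_v$, there is at most one irreducible $\pi_v'$ such that $\omega_v\otimes\pi_v\otimes\pi_v'$ has a nonzero invariant functional, and that functional is unique up to a scalar. Consequently a nonzero cuspidal theta lift is irreducible.
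\item[(T2)] \emph{Real dichotomy} \cite{Pa98}. At a real place, such a functional exists for exactly one signature of the $n$-dimensional space $W_v$.
\item[(T3)] \emph{Nonvanishing} \cite{Y14,GQT14}. If $L(\half,\pi\times\mu\tilde\nu)\ne0$, then $\theta_\nu\neq0$ for some $W$ of dimension $n$. (The doubling integral is then nonzero at the center. There the Eisenstein series vanishes on the incoherent constituents and is a theta integral on the coherent ones.)
\item[(T4)] \emph{The Rallis inner product formula} \cite{Y14,GQT14}. Let $S$ be a finite set of places containing those above $2p\infty$ and those where $E/\QQ$, $V$, $W$, $\pi$ or $\mu$ is ramified. Let $T$ be the set of finite split places in $S$. For pure tensors that are the standard spherical vectors outside $S$,
\[
\|\theta_\nu(\phi,f)\|^2=c\cdot L^T(\half,\pi\times\mu\tilde\nu)\prod_{v\in S}Z_{v,\nu}(\phi_v,f_v),
\]
where $c\neq0$ is independent of $\nu$. At a finite nonsplit place, $Z_{v,\nu}$ denotes the normalized doubling integral. It is independent of $\nu$, because $\nu_v=1$.
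\end{enumerate}

If $L(\half,\pi\times\mu\tilde\nu)=0$ for every admissible $\nu$, then the Main Theorem holds with $\vartheta=0$. So assume that this value is nonzero for some $\nu_0$, of weight $k_0$. Fix $W$ as in (T3), and take $S$ so large that $\theta_{\nu_0}$ is nonzero on vectors spherical outside $S$. By Proposition \ref{p:real}, \eqref{e:Zk} and (T2), the space $W_v$ matches $V_v$ at every real place.

Let $\pi'$ be the complex conjugate of the image of $\theta_{\nu_0}$. For $\nu$ of weight $k$ and $f'\in\pi'$ put
\[
P_\nu(\phi\otimes f\otimes f')=\int_{[\Un(W)]}\theta_\nu(D^k\phi,f)(g_2)\,f'(g_2)\,dg_2 .
\]
By Lemma \ref{l:capelli}(a), $P_\nu$ is invariant under the \emph{untwisted} action of $G_\infty$. By (T4), \eqref{e:Zk} and the nonvanishing of $Z_\infty$, we have $P_{\nu_0}\neq0$. Let $\ell_v$ be its local component at an infinite or nonsplit place, and put $\ell_\infty=\bigotimes_{v\mid\infty}\ell_v$.

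\begin{lemma}\label{l:fixed}
For every admissible $\nu$, the forms $\theta_\nu(D^k\phi,f)$ lie in $\overline{\pi'}$.
\end{lemma}

\begin{proof}
If these forms are not all zero, they span an irreducible cuspidal representation. By (T1) its local components do not depend on $\nu$. Indeed, at infinite and at nonsplit places there is no twist, and at finite split places \eqref{e:GJ} exhibits a partner $\pi_v'$ that is independent of $\nu$. Now apply (H3).
\end{proof}

\begin{lemma}\label{l:eta}
There is a cocycle $\eta\in\Hom_\bK(\wedge^{\dim\bD-q}\fp,\pi_\infty\otimes\pi_\infty')$ with $\ell_\infty(\varphi\wedge\eta)\neq0$.
\end{lemma}

\begin{proof}
By (T4) and \eqref{e:Zk}, $\|\ell_v(\phi,f,\cdot)\|^2$ is a nonzero multiple of $Z_v(\phi,f)$ at each infinite place. Propositions \ref{p:complex} and \ref{p:real}, with \eqref{e:Zsplit}, show that the $\bK$-map $\ell_\infty\circ\varphi$ from $\wedge^q\fp$ to the dual of $\pi_\infty\otimes\pi_\infty'$ is nonzero. So it pairs nontrivially with some cochain $\eta$ of complementary degree. By (H2) and Lemma \ref{l:capelli}(c), the unitary representation $\pi_\infty\otimes\pi_\infty'$ has the infinitesimal character of the trivial representation. Every cochain is then closed, by Kuga's lemma \cite[Chapter II]{BW}.
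\end{proof}

\subsection{The square of the period}
At $p$ we use the model $\cS(\bW_{\bar\fP})$. Put $\bL=M_n(\cO_{E,\bar\fP})$. Choose $f_p\in\pi_p$ and $f_p'\in\pi_p'$ with $\langle f_p,f_p'\rangle\neq0$. Choose $U_0=1+p^r\bL$, with $r\ge1$, so small that $U_p=U_0\times U_0\subset G(F\otimes\QQ_p)$ fixes $f_p\otimes f_p'$ and $\mu_{\bar\fP}\circ\det$ is trivial on $U_0$. Define
\[
\phi_\nu(x)=\tilde\nu_{\bar\fP}(\det x)\,\mathbf 1_{U_0}(x).
\]
Then $\omega(g)\phi_\nu=\nu_p(\det g)^{-1}\phi_\nu$ for $g\in U_p$. Note that $U_p$ does not depend on $\nu$.

\begin{proposition}\label{p:square}
There are a vector $\beta^p$ in the component of $\cS\otimes\pi\otimes\pi'$ away from $p\infty$, an element $t_1\in E^1(\bA_{F,f}^p)$, and $C\in\CC^\times$ with the following property. For every admissible $\nu$ of weight $k$, and $\chi=\mu\tilde\nu$, the number
\[
\mathcal P(\nu)=P_\nu\bigl((\varphi\wedge\eta)\otimes(\phi_\nu\otimes f_p\otimes f_p')\otimes\beta^p\bigr)
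\]
satisfies
\[
\mathcal P(\nu)^2=C\cdot\nu(t_1)\,\tilde\nu_\fP(\Delta)\,B(k)\,\cE_p(\chi)\,L(\half,\pi\times\chi).
\]
\end{proposition}

\begin{proof}
Write $\doteq$ for equality up to a nonzero factor independent of $\nu$. For each $v\in T$ choose $w\mid v$, with $w\mid\fP$ if $v\mid p$, and put $\ell_{v,\nu}=\ell_{w,\nu}$. For the other $v\in S$ put $\ell_{v,\nu}=\ell_v$. By (T1), on vectors spherical outside $S$ we have
\[
P_\nu=a(\nu)\bigotimes_{v\in S}\ell_{v,\nu}
\]
for a scalar $a(\nu)$. By Lemma \ref{l:fixed}, $\|\theta_\nu(D^k\phi,f)\|=\|P_\nu(\phi\otimes f\otimes\cdot)\|$. Thus (T4), \eqref{e:Zk} and \eqref{e:Zsplit} give
\begin{equation}\label{e:abs}
|a(\nu)|^2\doteq B(k)\,L^T(\half,\pi\times\chi).
\end{equation}

We next determine the phase. For an automorphic form put $(Jf)(g)=\overline{f(\bar g)}$. The automorphism $g\mapsto\bar g$ carries each irreducible representation of a unitary group to its contragredient \cite[Chapter 4]{MVW}; see \cite{Ad14} for the real case. So $J$ preserves $\pi$ and $\pi'$, by (H3). On vectors spherical outside $S$ it is a tensor product of local antilinear maps $J_v$. Lemma \ref{l:J} and the substitution $g\mapsto\bar g$ give $P_\nu\circ J=\overline{P_\nu}$. By (T1) there are scalars $e_v(\nu)$ with $\overline{\ell_{v,\nu}\circ J_v}=e_v(\nu)\ell_{v,\nu}$. Therefore
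\begin{equation}\label{e:phase}
a(\nu)^2=|a(\nu)|^2\prod_{v\in S}e_v(\nu).
\end{equation}

For $v\notin T$ the factor $e_v$ is independent of $\nu$. Let $v\in T$. The local description of $J_v$ in Lemma \ref{l:J} gives $\overline{\ell_{w,\nu}\circ J_v}\doteq\ell_{\bar w,\nu}$. Identify $E_w=F_v=E_{\bar w}$. The change of model from $\cS(\bW_{\bar w})$ to $\cS(\bW_w)$ has kernel
\[
\psi(-2\langle u,x\rangle)=\psi_w(\tr yx),\qquad y=-2\,\mathrm{diag}(\delta_j)\,{}^tu\,\mathrm{diag}(a_i),\qquad\det y=\Delta\det u .
\]
The Godement--Jacquet functional equation therefore gives
\begin{equation}\label{e:gamma}
e_v(\nu)\doteq\tilde\nu_w(\Delta)\,\epsilon(\half,\pi_w\otimes\chi_w,\psi_w)\,\frac{L(\half,\pi_{\bar w}\otimes\chi_{\bar w})}{L(\half,\pi_w\otimes\chi_w)}.
\end{equation}

It remains to choose the vectors. At $p$, the integrand of \eqref{e:GJ} at $\phi_\nu\otimes f_p\otimes f_p'$ is the constant $\langle f_p,f_p'\rangle$ on $U_0$. So the local functional is $\doteq1$. At $v\in T$ prime to $p$ the character $\nu_v$ is unramified. By \cite[Theorem 3.3]{GJ72} there is a finite sum of pure tensors $\beta_v$ with $\ell_{w,\nu}(\beta_v)=L(\half,\pi_w\otimes\chi_w)$ for all $\nu$. At such a place, the first two factors in \eqref{e:gamma} are together $\doteq\nu_v(t_v)$ for some $t_v\in E_v^1$. At finite nonsplit $v\in S$ take any $\beta_v$ with $\ell_v(\beta_v)\neq0$, and outside $S$ take the spherical vectors. Put $t_1=\prod t_v$. The proposition follows from \eqref{e:abs}, \eqref{e:phase}, \eqref{e:gamma} and Lemma \ref{l:eta}.
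\end{proof}

\section{Theta measures}\label{s:measure}

Let $\Gamma\subset G(F)$ be a torsion-free arithmetic subgroup, and let $\phi_f=\mathbf 1_\bL\otimes\phi^p\in\cS_f$ be fixed by $\Gamma$. Choose a $\Gamma$-stable $\cO_E$-lattice $\Lambda\subset\bW$ so small that $\langle\Lambda,\Lambda\rangle\subset\ZZ$ and $\rho(\Lambda\otimes\hat\ZZ)$ fixes $\phi_f$.

\subsection{An indefinite line bundle}
The torus $X=\bW_\RR/\Lambda$ is isogenous to $A^{n^2}$, with $A$ as in Section \ref{s:periods}. Let $L$ be the symmetric line bundle on $X$ whose sections are the functions with
\[
s(z+\lambda)=j_\lambda(z)s(z),\qquad j_\lambda(z)=e^{2\pi H(z,\lambda)+\pi H(\lambda,\lambda)}\qquad(\lambda\in\Lambda).
\]
It is rigidified at the origin, and $\Gamma$ acts on $(X,L)$. This pair extends, together with the action, to an abelian scheme $\cX$ over $R$ and a rigidified line bundle $\cL$.

For $\phi\in\cS$ put $s_\phi(z)=e^{\pi H(z,z)}\Theta(\rho_\infty(z)\phi)$. The commutation rule for $\rho$ and the invariance of $\Theta$ give, for $\lambda\in\bW$ and $y\in\bW_\RR$,
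\begin{gather}
s_\phi(z+\lambda)=j_\lambda(z)\,s_{\rho_f(-\lambda)\phi}(z),\label{e:translate}\\
s_{\bar\nabla_y\phi}=\partial_y^{0,1}s_\phi,\qquad s_{\nabla_y\phi}=\bigl(\partial_y^{1,0}-2\pi H(y,z)\bigr)s_\phi .\label{e:derivative}
\end{gather}
Hence $\phi_\infty\mapsto s_{\phi_\infty\otimes\phi_f}$ defines a $\Gamma$-equivariant map of complexes
\begin{equation}\label{e:dolbeault}
(C^\bullet,\mathsf d)\longrightarrow(\mathcal A^{0,\bullet}(X,L),\bar\partial).
\end{equation}
The function $H(y,z)$ is antiholomorphic in $z$ and vanishes at $0$. So \eqref{e:derivative} also shows that
\begin{equation}\label{e:taylor}
\bigl(Q(\partial^{1,0})s_\phi\bigr)(0)=\Theta(Q(\nabla)\phi)\qquad\text{for every polynomial }Q.
\end{equation}

\subsection{The formal group}
The formal group $\hat\cX$ is a formal torus with character group
\[
\bL^*=\{x\in\bW_{\bar\fP}:2\langle\Lambda_\fP,x\rangle\subset\ZZ_p\}\supset\bL .
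\]
Here $x$ corresponds to the character $\xi_x$ with value $\psi_p(2\langle u,x\rangle)$ at the torsion point $u\in\bW_\fP/\Lambda_\fP$. The Amice transform $m\mapsto\int\xi_x\,dm(x)$ identifies the $R$-valued measures on $\bL^*$ with the coordinate ring $\cR$ of $\hat\cX$. Let $\mathbf D^k$ be the operator obtained from $D^k$ by replacing $\nabla$ with $\partial^{1,0}$. By \eqref{e:period},
\begin{equation}\label{e:moments}
\mathbf D^k\xi_x=(-1)^{n|k|}\,\Omega^{-nk}\Delta^k(\det\bar x)^k\,\xi_x .
\end{equation}

We need to trivialize $\cL$ on $\hat\cX$. The following is a form of the canonical trivialization of Mazur--Tate \cite{MT83}; compare \cite{BK10}. It uses no positivity of $L$.

\begin{lemma}\label{l:generator}
There is a $\Gamma$-invariant generator $e$ of $\cL|_{\hat\cX}$ with the following property. At each torsion point $u\in\bW_\fP/\Lambda_\fP$, and for $\phi=\phi_\infty\otimes\phi_f$, the holomorphic part of the Taylor series of $s_\phi/e$ equals that of $s_{\rho_p(-u)\phi}$ at $0$.
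\end{lemma}

\begin{proof}
If $\fP^h=(a)$, then $\alpha=p^ha/\bar a$ generates $\fP^{2h}$ and $\alpha\bar\alpha=N:=p^{2h}$. The endomorphism $\bar\alpha$ is an automorphism of $\hat\cX$, and there is a unique rigidified isomorphism $\bar\alpha^*\cL\cong\cL^{N}$. We claim that there is a unique generator $e$ with
\begin{equation}\label{e:fixed}
e(0)=1,\qquad\bar\alpha^*e=e^N .
\end{equation}
Let $I\subset\cR$ be the augmentation ideal. The normalized generators form a torsor under $1+I$. The map $e\mapsto(\bar\alpha^*)^{-1}(e^N)$ on this torsor is equivariant for $f\mapsto(\bar\alpha^*)^{-1}(f)^N$. Since $p\mid N$, it is a contraction for the $(p,I)$-adic topology, and the claim follows. By uniqueness, $e$ is $\Gamma$-invariant and is compatible with pullback along inclusions of lattices.

Expand $e$ at the origin as a formal power series in $z$. Then \eqref{e:fixed} reads $\log e(\bar\alpha z)=N\log e(z)$. The eigenvalues of $\bar\alpha$ on monomials are $p$-adic units, so $e(z)=1$.

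Now put $\Lambda_r=(\bar\alpha/\alpha)^r\Lambda$. The form $\langle\,,\rangle$ is integral on $\Lambda_r$, so the preceding discussion applies to it. For large $r$, the point $u$ is represented by some $\lambda\in\Lambda_r$. The generators attached to $\Lambda$ and $\Lambda_r$ have the same pullback to $\bW_\RR/\bar\alpha^r\Lambda$, where $\lambda$ is again a point of the formal group. On $\bW_\RR/\Lambda_r$ this point is the origin. It follows that $e(z+\lambda)=j_\lambda(z)$. By \eqref{e:translate}, $s_\phi/e$ has the expansion $s_{\rho_f(-\lambda)\phi}$ at $u$.

Finally, the components of $\lambda$ away from $\fP$ lie in the completion of $\Lambda$, and $\langle\lambda_\fP,\lambda_{\bar\fP}\rangle\in\ZZ_p$ because both vectors lie in $\Lambda_r\otimes\ZZ_p$. Hence $\rho_f(-\lambda)\phi=\rho_p(-u)\phi$.
\end{proof}

\subsection{A measure-valued cohomology class}
Write $\Meas$ for bounded $\CC_p$-valued measures. For $\phi'\in\cS_f$, let $\Theta_k(\phi')$ be the $q$-form on $\bD$ whose lift to $G_\infty$ is $g\mapsto\Theta(D^k\omega(g)\varphi\otimes\phi')$.

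\begin{proposition}\label{p:class}
There is a class $m\in H^q(\Gamma,\Meas(\bL^*))$ with the following property. Let $h$ be a locally constant function on $\bL^*$ such that $h(x)(\det\bar x)^k$ is $\Gamma$-invariant. Then $\Theta_k(h\phi_f)$ is closed and $\Gamma$-invariant, and in $H^q(\Gamma,\CC_p)$ we have
\[
\int_{\bL^*}h(x)(\det\bar x)^k\,dm(x)=(-1)^{n|k|}\,\Omega^{nk}\Delta^{-k}\,[\Theta_k(h\phi_f)] .
\]
\end{proposition}

\begin{proof}
Write $H^\bullet_\Gamma$ for equivariant sheaf cohomology. The group $\Gamma$ acts freely on the contractible manifold $\bD$. So $H^\bullet_\Gamma(X(\CC),L)$ receives the cohomology of the double complex of $\Gamma$-invariant forms on $\bD$ with values in $\mathcal A^{0,\bullet}(X,L)$, by integration over smooth simplices. The cochains $\Phi^j$ of Lemma \ref{l:cocycle} define $G_\infty$-invariant $C^\bullet$-valued forms on $\bD$. Their images under \eqref{e:dolbeault}, with suitable signs, form a cocycle of total degree $q$. Let $\kappa\in H^q_\Gamma(X(\CC),L)$ be its class, normalized so that the component in $\mathcal A^{0,0}$ comes from $\varphi$.

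The group $\Gamma$ has a finite classifying space, so its cohomology commutes with inverting $p$. The spectral sequence $H^i(\Gamma,H^j)\Rightarrow H_\Gamma^{i+j}$, flat base change and GAGA give
\[
H^q_\Gamma(X(\CC),L)=H^q_\Gamma(\cX,\cL)[1/p].
\]
Pull $\kappa$ back along the equivariant morphism $\mathrm{Spec}\,\cR\to\cX$ and divide by $e$. The source is affine, so the result is a class
\[
m\in H^q(\Gamma,\cR[1/p])=H^q(\Gamma,\Meas(\bL^*)).
\]

Write $h(x)=\sum_uc_u\psi_p(2\langle u,x\rangle)$, a finite sum over torsion points. By \eqref{e:moments}, integration of $h(x)(\det\bar x)^k$ corresponds to the functional
\[
f\longmapsto(-1)^{n|k|}\Omega^{nk}\Delta^{-k}\sum_uc_u\,(\mathbf D^kf)(u)
\]
on $\cR[1/p]$. It is $\Gamma$-invariant. It factors through the surjection onto $\cO(Z)$, where $Z\subset X$ is an infinitesimal neighborhood of $X[\fP^r]$ for some $r$. So the left side of the proposition depends only on $\kappa|_Z\in H^q(\Gamma,H^0(Z,L))$.

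We compute $\kappa|_Z$ analytically. Send a smooth section to the holomorphic part of its Taylor series along $Z$, and send forms of positive degree to zero. This is an equivariant map from the Dolbeault resolution to $L|_Z$, extending the restriction map $L\to L|_Z$. Hence $\kappa|_Z$ is represented by the Taylor series along $Z$ of the $q$-form $g\mapsto s_{\omega(g)\varphi\otimes\phi_f}$. By Lemma \ref{l:generator} and \eqref{e:taylor}, the sum $\sum_uc_u\mathbf D^k(\,\cdot\,/e)(u)$ takes this form to $\sum_uc_u\Theta_k(\rho_p(-u)\phi_f)$. By \eqref{e:split}, this equals $\Theta_k(h\phi_f)$.
\end{proof}

\subsection{Proof of the Main Theorem}
We first show that there is $\vartheta_0\in\Meas(\cG)$ such that, for every admissible $\nu$ of weight $k$,
\begin{equation}\label{e:interp}
\int_\cG\hat\nu\,d\vartheta_0=(-1)^{n|k|}\,\Omega^{nk}\Delta^{-k}\,\mathcal P(\nu).
\end{equation}
By linearity we may suppose that $\beta^p=\phi^p\otimes f^p\otimes f'^p$ is a pure tensor. Choose a neat compact open subgroup $U\subset G(\bA_{F,f})$ with $p$-component $U_p$, whose prime-to-$p$ part fixes $\phi^p$, $f^p$ and $f'^p$. By weak approximation,
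\[
Y=G(F)\backslash\bD\times G(\bA_{F,f})/U=\bigsqcup_i\Gamma_i\backslash\bD,\qquad\Gamma_i=G(F)\cap g_iUg_i^{-1},
\]
with representatives $g_i$ that are trivial at $p$.

The function $g\mapsto\nu(\det g)\,\Theta(\omega(g)(D^k\varphi\otimes\phi_\nu\otimes\phi^p))$ defines a closed $q$-form $\Theta_\nu$ of moderate growth on $Y$. By Lemma \ref{l:capelli}(a), its restriction to the $i$th component is
\[
\nu(\det g_i)\,\Theta_k(\phi_\nu\otimes\omega(g_i)\phi^p).
\]
The cocycle $\eta$ and the vectors $f_p,f_p',f^p,f'^p$ define a closed rapidly decreasing form $\eta_Y$ on $Y$, independent of $\nu$. After scaling $\eta_Y$ by a constant that depends on the Haar measures,
\[
\mathcal P(\nu)=\int_Y\Theta_\nu\wedge\eta_Y .
\]
By a theorem of Borel \cite[Section 5]{Bo81}, $\eta_Y$ differs from a compactly supported form by the differential of a rapidly decreasing form. By Stokes' theorem and Poincar\'e duality, there are classes $\zeta_i\in H_q(\Gamma_i,\CC)$, independent of $\nu$, such that
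\[
\mathcal P(\nu)=\sum_i\nu(\det g_i)\,\bigl\langle[\Theta_k(\phi_\nu\otimes\omega(g_i)\phi^p)],\zeta_i\bigr\rangle .
\]

Let $m_i$ be the class of Proposition \ref{p:class} for $\Gamma_i$ and $\mathbf 1_\bL\otimes\omega(g_i)\phi^p$. For $x\in U_0$, let $t(x)\in\cG$ be the class of the element of $E^1(F\otimes\QQ_p)$ with $\bar\fP$-component $\det x$. For $\gamma\in\Gamma_i$ we have $t(\gamma x)=t(x)$, because $\det\gamma\in E^1(F)$ lies in $U^p$ away from $p$. Moreover
\[
\hat\nu(t(x))=\tilde\nu_{\bar\fP}(\det x)\,(\det\bar x)^k .
\]
Thus $t_*(m_i|_{U_0})$ is a class with coefficients in the trivial module $\Meas(\cG)$. Put
\[
\vartheta_0=\sum_i[\det g_i]*\bigl\langle t_*(m_i|_{U_0}),\zeta_i\bigr\rangle,
\]
where $[t]$ is the Dirac measure at $t$. Proposition \ref{p:class} with $h=\phi_\nu$ gives \eqref{e:interp}.

Now square \eqref{e:interp} and apply Proposition \ref{p:square}. Since $B(k)$ contains $\Delta^k$, the factors involving $\Delta$ combine to
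\[
\Delta^{-2k}\cdot\Delta^k\cdot\tilde\nu_\fP(\Delta)=\hat\nu(t_2),
\]
where $t_2\in E^1(F\otimes\QQ_p)$ has $\fP$-component $\Delta$. Also $\nu(t_1)=\hat\nu(t_1)$. So $\vartheta_0$ satisfies \eqref{e:main} with $t_0=t_1t_2$, up to a nonzero constant independent of $\nu$. Dividing $\vartheta_0$ by a square root of that constant gives $\vartheta$. \qed

\section{Examples: $\GL(2)$ and CM forms}\label{s:examples}

\subsection{Weight two forms}
We say that a cuspidal representation $\Pi$ of $\PGL_2(\bA_F)$ has \emph{weight two} if $\Pi_\infty$ is cohomological with trivial coefficients.

\begin{corollary}\label{c:GL2}
Let $\Pi$ be any weight two cuspidal representation of $\PGL_2(\bA_F)$, and let $\mu$ satisfy \eqref{e:mu} with $n=2$. There are $\vartheta\in\Meas(\cG)$ and $t_0\in\cG$ such that, for every admissible $\nu$ of weight $k$ and $\chi=\mu\tilde\nu$,
\[
\Bigl(\int_\cG\hat\nu\,d\vartheta\Bigr)^2=\hat\nu(t_0)\,\Omega^{4k}(2\pi i)^{2|k|}\prod_{\sigma\in\Sigma}k_\sigma!\,(k_\sigma+1)!\cdot\cE_p(\chi)\,L(\half,\Pi_E\otimes\chi).
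\]
\end{corollary}

\begin{proof}
A Hermitian plane $V'$ determines a quaternion algebra $B\supset E$ such that
\[
\Un(V')(\bA_F)/E^1(\bA_F)=B_\bA^+/\bA_F^\times,\qquad B_\bA^+=\{b\in B_\bA^\times:\mathrm{Nrd}\,b\in N_{E/F}\bA_E^\times\}.
\]
Take $V$ split, and let $\pi$ be an irreducible constituent of the restriction to $\Un(V)$ of the forms in $\Pi$. Then (H1) and (H2) hold. The local factors of $L(s,\pi\times\chi)$ and $L(s,\Pi_E\otimes\chi)$ agree at split and at unramified places. At the finitely many other places, both are independent of $\nu$ and finite at $s=\half$, since $\Pi_v$ is unitary and generic.

It remains to check (H3). The representations in question have trivial central character. Cusp forms on $\Un(V')$ with trivial central character are restrictions of cusp forms on $B_\bA^\times/\bA_F^\times$ to the open subgroup $B^\times B_\bA^+=\ker(\epsilon_{E/F}\circ\mathrm{Nrd})$. Since $B_v^+$ has index at most two in $B_v^\times$, the restriction of one cuspidal representation of $B_\bA^\times$ is multiplicity free. If two such restrictions share a constituent, then the two Jacquet--Langlands transfers have the same base change to $E$. By multiplicity one for $B^\times$, the two representations are then equal or differ by $\epsilon_{E/F}\circ\mathrm{Nrd}$. In either case they restrict to the same space of functions.
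\end{proof}

For the example of the introduction, normalize $\chi_{{\rm can},\infty}(z)=(z/|z|)^{-1}$ and take $\mu=\chi_{\rm can}^2\circ N_{E/K}$. We have $\chi_{\rm can}^2=\tilde\nu_1$, where $\nu_1$ is ramified only at $7$ and is given there by reduction to $\{\pm1\}$. The prime $7$ is inert in $\QQ(i)$, so $\nu_1\circ N_{E/K}$ is trivial at $7$. Its powers are therefore admissible, and they give the characters $\chi_{\rm can}^{2k+2}\circ N_{E/K}$.

\subsection{Hecke characters and CM forms}
For $n=1$ and $\pi$ trivial, (H1)--(H3) hold. The Main Theorem then gives a square root $\vartheta_\mu$ of the anticyclotomic $p$-adic $L$-function of $\mu$, although $E$ need not be a CM field. A measure on $\cG$ is determined by its values on finite order characters. So the measure that interpolates the right side of \eqref{e:main} is the convolution square of $\vartheta_\mu$. In particular, if $L(\half,\mu\tilde\nu)=0$, then this $p$-adic $L$-function vanishes at $\hat\nu$ together with all of its first derivatives. The same holds in every rank.

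Finally, the $L$-value attached to both torus periods in Chan's identity \cite{Ch18} is
\[
L(\half,\pi_{\chi_1}\otimes\pi_{\chi_2})=L(\half,\chi_1\chi_2)\,L(\half,\chi_1^c\chi_2),\qquad\chi_1^c(x)=\chi_1(\bar x).
\]
Suppose that $\chi_1\chi_2=\mu\tilde\nu$ and $\chi_1^c\chi_2=\mu'\tilde\nu'$, where $\mu,\mu'$ satisfy \eqref{e:mu} with $n=1$ and $\nu,\nu'$ are admissible. Then the measure $\vartheta_\mu\otimes\vartheta_{\mu'}$ on $\cG\times\cG$ interpolates a square root of this value as both characters vary.

\begin{thebibliography}{EHLS20}
\bibitem[Ad14]{Ad14} J. Adams, \emph{The real Chevalley involution}, Compos. Math. 150 (2014).
\bibitem[BK10]{BK10} K. Bannai and S. Kobayashi, \emph{Algebraic theta functions and the $p$-adic interpolation of Eisenstein--Kronecker numbers}, Duke Math. J. 153 (2010).
\bibitem[BG18]{BG18} F. Bergunde and L. Gehrmann, \emph{Leading terms of anticyclotomic Stickelberger elements and $p$-adic periods}, Trans. Amer. Math. Soc. 370 (2018).
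\bibitem[BDP13]{BDP13} M. Bertolini, H. Darmon and K. Prasanna, \emph{Generalized Heegner cycles and $p$-adic Rankin $L$-series}, Duke Math. J. 162 (2013).
\bibitem[Bo81]{Bo81} A. Borel, \emph{Stable real cohomology of arithmetic groups II}, in Manifolds and Lie groups, Birkh\"auser, 1981.
\bibitem[BW]{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., AMS, 2000.
\bibitem[Br11]{Br11} M. Brako\v cevi\'c, \emph{Anticyclotomic $p$-adic $L$-function of central critical Rankin--Selberg $L$-value}, arXiv:1007.5124.
\bibitem[Ch18]{Ch18} C. Chan, \emph{Period identities of CM forms on quaternion algebras}, arXiv:1807.09435.
\bibitem[EHLS20]{EHLS20} E. Eischen, M. Harris, J.-S. Li and C. Skinner, \emph{$p$-adic $L$-functions for unitary groups}, Forum Math. Pi 8 (2020).
\bibitem[Fi06]{Fi06} T. Finis, \emph{Divisibility of anticyclotomic $L$-functions and theta functions with complex multiplication}, Ann. of Math. 163 (2006).
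\bibitem[GQT14]{GQT14} W. T. Gan, Y. Qiu and S. Takeda, \emph{The regularized Siegel--Weil formula (the second term identity) and the Rallis inner product formula}, Invent. Math. 198 (2014).
\bibitem[GT16]{GT16} W. T. Gan and S. Takeda, \emph{A proof of the Howe duality conjecture}, J. Amer. Math. Soc. 29 (2016).
\bibitem[GJ72]{GJ72} R. Godement and H. Jacquet, \emph{Zeta functions of simple algebras}, Lecture Notes in Math. 260, 1972.
\bibitem[Ha93]{Ha93} M. Harris, \emph{$L$-functions of $2\times2$ unitary groups and factorization of periods of Hilbert modular forms}, J. Amer. Math. Soc. 6 (1993).
\bibitem[Ho89]{Ho89} R. Howe, \emph{Transcending classical invariant theory}, J. Amer. Math. Soc. 2 (1989).
\bibitem[HU91]{HU91} R. Howe and T. Umeda, \emph{The Capelli identity, the double commutant theorem, and multiplicity-free actions}, Math. Ann. 290 (1991).
\bibitem[Hs14]{Hs14} M.-L. Hsieh, \emph{Special values of anticyclotomic Rankin--Selberg $L$-functions}, Doc. Math. 19 (2014).
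\bibitem[Ka26]{Ka26} K. Kallal, \emph{A Fourier expansion principle for coherent cohomology of powers of Tate curves}, arXiv:2610.25772.
\bibitem[KS25]{KS25} G. Kings and J. Sprang, \emph{Eisenstein--Kronecker classes, integrality of critical values of Hecke $L$-functions and $p$-adic interpolation}, Ann. of Math. 202 (2025).
\bibitem[KS26]{KS26} G. Kings and J. Sprang, \emph{$p$-adic $L$-functions for Hecke characters of totally imaginary fields}, arXiv:2603.15446.
\bibitem[K94]{K94} S. Kudla, \emph{Splitting metaplectic covers of dual reductive pairs}, Israel J. Math. 87 (1994).
\bibitem[LZZ18]{LZZ18} Y. Liu, S. Zhang and W. Zhang, \emph{A $p$-adic Waldspurger formula}, Duke Math. J. 167 (2018).
\bibitem[MT83]{MT83} B. Mazur and J. Tate, \emph{Canonical height pairings via biextensions}, in Arithmetic and geometry I, Birkh\"auser, 1983.
\bibitem[Mi08]{Mi08} A. M\'inguez, \emph{Correspondance de Howe explicite: paires duales de type II}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).
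\bibitem[MVW]{MVW} C. M{\oe}glin, M.-F. Vign\'eras and J.-L. Waldspurger, \emph{Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. 1291, 1987.
\bibitem[Pa98]{Pa98} A. Paul, \emph{Howe correspondence for real unitary groups}, J. Funct. Anal. 159 (1998).
\bibitem[So96]{So96} A. Sofer, \emph{$p$-adic interpolation of square roots of central values of Hecke $L$-series}, Duke Math. J. 83 (1996).
\bibitem[W85]{W85} J.-L. Waldspurger, \emph{Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie}, Compositio Math. 54 (1985).
\bibitem[Y14]{Y14} S. Yamana, \emph{$L$-functions and theta correspondences}, Invent. Math. 196 (2014).
\bibitem[Ya97]{Ya97} T. Yang, \emph{Theta functions and Hecke $L$-functions}, J. Reine Angew. Math. 485 (1997).
\end{thebibliography}

\end{document}
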